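# The complexity of deciding submodular width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Submodular width is the hypergraph parameter that governs the fixed-parameter tractability of conjunctive queries and constraint satisfaction problems. The standard way of computing it solves doubly exponentially many linear programs. We prove that, for every fixed rational $k>2$, deciding whether a hypergraph has submodular width at most $k$ is coNEXPTIME-complete. The problem is therefore not in P, and it has no exponential-time algorithm unless EXPTIME = NEXPTIME. The reduction resembles a covering argument from the study of Markov equivalence of graphical models. The same construction shows that it is undecidable whether the entropic width is at least $k$.

## 1 Introduction

Width parameters describe how the structure of a hypergraph limits the cost of evaluating a query or solving a constraint satisfaction problem on it. For each parameter, a basic question is how hard it is to recognize the hypergraphs of width at most $k$. For fixed $k$, this can be done in polynomial time for treewidth [4] and hypertree width [8]. For fractional hypertree width [9], Fischl, Gottlob, and Pichler [7] show NP-completeness already at $k=2$, and the exact value can be computed in exponential time [17].

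Marx [15] introduced submodular width. Assuming the exponential time hypothesis, he proved that a recursively enumerable class of hypergraphs gives a fixed-parameter tractable constraint satisfaction problem exactly when this width is bounded. Abo Khamis, Ngo, and Suciu [1] give a query evaluation algorithm with the width as its exponent. They also express the width as a maximum of linear programs, one for each way of choosing a bag from every tree decomposition. Lanzinger, Merkl, and Suciu [14] separate submodular width from its normal, linear, and entropic variants. To our knowledge, the complexity of recognizing it has remained open. The hardness results for related optimization problems in [10, 11] concern normal polymatroids and do not carry over to general ones. We determine the complexity for every rational $k>2$.

Our encoding of assignments and terms follows Mogensen and Hansen [16], who build on a reduction in [5]. They characterize Markov equivalence of certain graphs by requiring every collider path to be *covered*. With two nodes per Boolean variable, a path selects a truth assignment, and the ancestors of the selected nodes evaluate a formula in disjunctive normal form. Covering all paths then amounts to a tautology. In this paper, tree decompositions take the place of paths, a decomposition is covered if one of its bags has large rank, and polymatroid closure takes the place of ancestry. A graph fixes its ancestor relation, but the polymatroid can be chosen, and it can store an arbitrary Boolean function. This raises the complexity by an exponential.

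We use three other known devices. Controlling tree decompositions by means of two cliques goes back to Arnborg, Corneil, and Proskurowski [2]. Representing a linear map by its graph is classical [18], and encodings of this kind underlie the undecidability results in [13]. Assigning a coordinate to each set that should fail to span comes from secret sharing [12].

Section 2 defines submodular width and describes it in terms of covered orderings. Section 3 introduces *covering systems* and shows that they are hard to solve. Section 4 represents a covering system by a hypergraph. In Section 5 we prove the completeness theorem and the result on entropic width.

## 2 Submodular width

We begin with an example that shows the two mechanisms behind the proof.

**Example 1.** Consider the cycle on vertices $1,2,3,4$. Up to enlarging bags, it has two tree decompositions, with bags $\{123,134\}$ and $\{124,234\}$. Let $h$ be monotone and submodular, with $h(\emptyset)=0$ and $h\le1$ on each edge. For both decompositions to be expensive, $h$ must be large on some bag of each. This is a conjunction of disjunctions.

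Submodularity makes the choices conflict. For instance,
$$h(123)+h(234)\le h(12)+h(23)+h(34)\le3,$$
and the other three choices are symmetric. Some decomposition therefore has $h\le3/2$ on both bags. The function $h(A)=|A|/2$ attains this value.

### 2.1 Polymatroids and tree decompositions

A *hypergraph* $H$ is a finite vertex set together with a family of subsets, called edges, whose union is the vertex set. In its *primal graph*, two vertices are adjacent if they lie in a common edge. A *tree decomposition* is a tree with a set of vertices, called a bag, at each node. Every edge must lie in a bag, and the nodes whose bags contain a given vertex must form a subtree. It is well known that every clique of the primal graph then lies in a bag. Thus $H$ and its primal graph have the same tree decompositions.

A *polymatroid* is a monotone submodular set function $h$ with $h(\emptyset)=0$. We write $h(A\mid B)=h(A\cup B)-h(B)$, and commas in arguments denote unions. The function $h(\cdot\mid B)$ is again a polymatroid, and it does not increase when $B$ grows. Nonnegative vertex weights define a polymatroid by summation. If each vertex is assigned a subspace of a vector space, then the dimension of the sum of subspaces is also a polymatroid.

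**Definition 2 (Submodular width [15]).** A polymatroid $h$ on the vertices of $H$ is *edge-dominated* if $h(e)\le1$ for every edge $e$. Let $\operatorname{width}_h(H)$ be the minimum, over tree decompositions, of the largest value of $h$ on a bag. The *submodular width*, $\operatorname{subw}(H)$, is the maximum of $\operatorname{width}_h(H)$ over edge-dominated polymatroids.

The maximum exists by compactness. We will use the following form of Shearer's inequality [6].

**Lemma 3.** *Let $y_A\ge0$ satisfy $\sum_{A\ni v}y_A\ge1$ for every $v\in B$. Then $h(B)\le\sum_Ay_Ah(A)$ for every polymatroid $h$.*

*Proof.* Enumerate $B$ as $v_1,v_2,\dots$ and give $v_i$ the weight $h(v_i\mid v_1,\dots,v_{i-1})\ge0$. The weights sum to $h(B)$. By submodularity, those in $A$ sum to at most $h(A)$. ∎

### 2.2 Covered orderings

Assume that the vertex set is partitioned into cliques $P$ and $Q$ of the primal graph, and that every vertex of $P$ has a neighbor in $Q$. For $R\subseteq Q$, let $\operatorname{nb}(R)$ be the set of vertices of $P$ with a neighbor in $R$. An ordering $q_1,\dots,q_m$ of $Q$ has *prefixes* and *bags*
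$$R_i=\{q_1,\dots,q_i\},\qquad B_i=\operatorname{nb}(R_i)\cup\{q_i,\dots,q_m\}.$$
We say that $h$ *covers* the ordering at level $K$ if $h(B_i)\ge K$ for some $i$.

**Proposition 4.** *We have $\operatorname{width}_h(H)\ge K$ if and only if $h$ covers every ordering of $Q$ at level $K$.*

*Proof.* The bags $B_1,\dots,B_m$, arranged on a path, form a tree decomposition. This gives one direction.

Now take any tree decomposition, and number the nodes on the path from a bag containing $Q$ to a bag containing $P$. A vertex $q\in Q$ occurs on an initial segment of this path, ending at some position $\lambda(q)$. A vertex $p\in P$ occurs on a final segment. If $p$ and $q$ are adjacent, they share a bag, and the node of the path closest to that bag contains both. Hence $p$ occurs at all positions from $\lambda(q)$ onward.

Order $Q$ by nondecreasing $\lambda$. The bag at position $\lambda(q_i)$ contains $B_i$, and the other direction follows by monotonicity. ∎

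## 3 Covering systems

In this section we study an intermediate problem. It prescribes polynomially many values of a polymatroid and imposes exponentially many disjunctions.

**Definition 5 (Covering system).** A *covering system* consists of:

- a finite set $U$;
- a list $\mathcal E$ of at least two sets $E\subseteq U$, each with an integer value $c(E)\ge0$, where $U$ itself is listed with value $\rho\ge6$;
- an integer $s\ge2$ and sets $N_j\subseteq U$, indexed by a set $J$ with $2s+2$ elements.

Integers are written in unary. We put $N(A)=\bigcup_{j\in A}N_j$. A polymatroid $h$ on $U$ is an *$\varepsilon$-solution* if the following hold.

**(S1)** $|h(E)-c(E)|\le\varepsilon$ for all $E\in\mathcal E$.

**(S2)** Whenever $A\subset A'\subseteq J$, $|A|=s$, and $|A'|=s+1$,
$$h(N(A))\ge12s-\varepsilon\quad\text{or}\quad h(N(A'))\ge12s+6-\varepsilon.$$

A *solution* is a $0$-solution.

We reduce from the following problem. Let $F$ be a Boolean formula in the $n$ variables
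$$\omega=(z,a_1,a_2,a_3,t_1,t_2,t_3),$$
where $z$ is a string of bits, each *address* $a_r$ has $s$ bits, and each $t_r$ is one bit. An assignment is *consistent* with $\phi:\{0,1\}^s\to\{0,1\}$ if $t_r=\phi(a_r)$ for $r=1,2,3$. We say that $F$ is *oracle satisfiable* if there is a $\phi$ such that every consistent assignment satisfies $F$. Babai, Fortnow, and Lund [3] prove that deciding this is NEXPTIME-complete.

We may assume $s\ge2$. We may also assume that $F$ is a disjunction of terms with at most three literals each. To see this, write $\neg F$ as $\exists z'\,F'$ with $F'$ a 3CNF, append $z'$ to $z$, and replace $F$ by $\neg F'$.

**Theorem 6.** *From $F$ one can construct a covering system in polynomial time with the following properties. If $F$ is oracle satisfiable, the system has a solution. If not, it has no $\varepsilon$-solution with $\varepsilon<1/(6n2^n)$.*

The rest of the section proves this theorem.

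### 3.1 Registers and links

Let $\Omega=\{0,1\}^n$ and $L=[n]\times\{0,1\}$. As in [16], an assignment selects one of two elements for each variable, and we put
$$S_i(\omega)=\{(l,\omega_l):l\le i\}\subseteq L.$$
Let $J=([s]\times\{0,1\})\cup\{y,y'\}$. For an address $a$, define
$$A_0(a)=\{(m,a_m):m\le s\},\qquad A_1(a)=A_0(a)\cup\{y\},$$
where $a_m$ here denotes the $m$th bit of $a$.

The set $U$ consists of disjoint *registers* and some further elements called *keys*. The list $\mathcal E$ prescribes the following values for the registers and their elements.

| Register | Indices | Elements | Value of an element | Value of the register |
|---|---|---|---|---|
| $Z^{i,\nu}$ | $i\in[n]$, $\nu\in\{0,1\}$ | $Z^{i,\nu}_\ell$, $\ell\in L$ | $1$ | $2$ |
| $X^{r,t}$ | $r\in[3]$, $t\in\{0,1\}$ | $X^{r,t}_j$, $j\in J$ | $2$ | $2(s+t)$ |
| $G_\tau$ | $\tau$ a term of $F$ | a single element | $2$ | $2$ |

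A set as subscript selects the corresponding elements of a register. The value $\rho$ of $U$ is the sum of the values of all registers. We let $N_j$ consist of the six elements $X^{r,t}_j$.

A *link* has a *target* $Z$, which is one of the registers $Z^{i,\nu}$, and a *source* $\Sigma$, which is a union of other registers. It also has subsets $\Sigma_\ell\subseteq\Sigma$ for $\ell\in L$, and a key $\kappa$ of its own. Let $d$ be the sum of the values of the registers in $\Sigma$. The link adds the following equations to $\mathcal E$:
$$h(\kappa)=d,\qquad h(\kappa,\Sigma)=d+2,\qquad h(\kappa,Z_\ell)=h(\kappa,Z_\ell,\Sigma_\ell)=d+1\quad(\ell\in L).\tag{1}$$
We write $\Sigma_S=\bigcup_{\ell\in S}\Sigma_\ell$. The system has two kinds of links.

*Formula links.* There is one for each target $Z^{n,\nu}$. Its source is the union of all $X^{r,t}$ and all $G_\tau$. For $\ell=(l,b)$, the set $\Sigma_\ell$ consists of:

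- the three elements $X^{r,1}_y$;
- the elements $X^{r,0}_{(m,b)}$ and $X^{r,1}_{(m,b)}$, if variable $l$ is the $m$th bit of $a_r$;
- the whole register $X^{r,1-b}$, if variable $l$ is $t_r$;
- every $G_\tau$ such that setting variable $l$ to $b$ falsifies $\tau$.

It follows that, for every assignment $\omega$,
$$\Sigma_{S_n(\omega)}=\bigcup_{r=1}^3\Big(X^{r,t_r}_{A_{t_r}(a_r)}\cup X^{r,1-t_r}\Big)\ \cup\ \{G_\tau:\omega\text{ falsifies }\tau\}.\tag{2}$$

*Elimination links.* There is one for each $2\le i\le n$, each target $Z^{i-1,\nu}$, and each $b\in\{0,1\}$. Its source is $Z^{i,0}\cup Z^{i,1}$. Every $\Sigma_\ell$ contains $Z^{i,0}_{(i,b)}$ and $Z^{i,1}_{(i,b)}$. If $\ell$ belongs to a variable $l<i$, then $\Sigma_\ell$ also contains $Z^{i,0}_\ell$ and $Z^{i,1}_\ell$. Hence, when $\omega_i=b$,
$$\Sigma_{S_{i-1}(\omega)}=Z^{i,0}_{S_i(\omega)}\cup Z^{i,1}_{S_i(\omega)}.\tag{3}$$

This completes the construction, which has polynomial size.

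### 3.2 From a solution to an oracle

A link transfers the property of being spanned from its source to its target.

**Lemma 7.** *Let $h$ be an $\varepsilon$-solution. For every link and every $S\subseteq L$ with $|S|\le n$,*
$$h(Z\mid Z_S)\le h(\Sigma\mid\Sigma_S)+3n\varepsilon.$$

*Proof.* By (1), $h(\Sigma_\ell\mid\kappa,Z_\ell)\le2\varepsilon$. Therefore
$$\begin{aligned}
d+2-\varepsilon\le h(\kappa,\Sigma)&\le h(\kappa,Z_S,\Sigma_S)+h(\Sigma\mid\Sigma_S)\\
&\le h(\kappa)+h(Z_S)+2n\varepsilon+h(\Sigma\mid\Sigma_S).
\end{aligned}$$
Now use $h(\kappa)\le d+\varepsilon$, $h(Z)\le2+\varepsilon$, and $n\ge3$. ∎

**Proposition 8.** *If $F$ is not oracle satisfiable and $h$ is an $\varepsilon$-solution, then $6n2^n\varepsilon\ge1$.*

*Proof.* For each address $a$, apply (S2) to $A_0(a)\subset A_1(a)$. Put $\phi(a)=0$ if the first alternative holds, and $\phi(a)=1$ otherwise. We claim that, with $t=\phi(a)$ and for every $r$,
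$$h\big(X^{r,t}\mid X^{r,t}_{A_t(a)}\big)\le2n\varepsilon.\tag{4}$$

Suppose $t=0$. Bound the two other registers $X^{r',0}$ by their values, and the $3s$ selected elements of the registers $X^{r',1}$ by theirs. This gives
$$12s-\varepsilon\le h\big(X^{r,0}_{A_0(a)}\big)+2(2s+\varepsilon)+3s(2+\varepsilon).$$
The left side of (4) is thus at most $(3s+4)\varepsilon$.

Suppose $t=1$. Bounding all five other registers by their values gives
$$12s+6-\varepsilon\le h\big(X^{r,1}_{A_1(a)}\big)+2(2s+2+\varepsilon)+3(2s+\varepsilon).$$
The left side of (4) is then at most $7\varepsilon$. Since $n\ge3s+3$, the claim follows in both cases.

By assumption, some assignment $\omega$ is consistent with $\phi$ and falsifies every term. Put
$$u_i=\max_\nu h\big(Z^{i,\nu}\mid Z^{i,\nu}_{S_i(\omega)}\big).$$
For the formula links, (2) and (4) give $h(\Sigma\mid\Sigma_{S_n(\omega)})\le6n\varepsilon$. Hence $u_n\le9n\varepsilon$ by Lemma 7. For the elimination links with $b=\omega_i$, (3) and Lemma 7 give $u_{i-1}\le2u_i+3n\varepsilon$. It follows that
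$$u_1+3n\varepsilon\le2^{n-1}\cdot12n\varepsilon.$$
The set $S_1(\omega)$ has a single element, so (S1) gives $u_1\ge1-2\varepsilon$. The result follows. ∎

### 3.3 From an oracle to a solution

**Proposition 9.** *If $F$ is oracle satisfiable, the system has a solution.*

*Proof.* Let $\phi$ witness oracle satisfiability, and let $\mathbb F$ be a sufficiently large finite field. We assign a subspace to each element of $U$ and let $h$ be $2^{1-n}$ times the dimension function. The ambient space is a direct sum with one space for each register.

*Registers.* Each $G_\tau$ is a copy of $\mathbb F^\Omega$. Each $Z^{i,\nu}$ spans a copy of $\mathbb F^\Omega$, in which $Z^{i,\nu}_{(l,b)}$ is spanned by the basis vectors $\mathbf e_\omega$ with $\omega_l\ne b$.

The space of $X^{r,t}$ has one summand $\mathbb F^{s+t}$ for each $\omega\in\Omega$. In each summand we choose vectors indexed by $J$, and $X^{r,t}_j$ is spanned by the $j$th vectors of all summands. Let $a_r$ be the $r$th address of $\omega$. We require every $s+t$ of the vectors in summand $\omega$ to form a basis, with one exception: if $t\ne\phi(a_r)$, then those indexed by $A_t(a_r)$ span only a hyperplane. To achieve this, first place the exceptional vectors, if there are any, in general position in a hyperplane. Then choose each further vector outside all proper subspaces spanned by earlier ones.

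The values in the table now hold. The keys will lie in the ambient space, so $h(U)=\rho$.

*Condition (S2).* In a summand of $X^{r,1}$, any $s$ vectors are independent. In a summand of $X^{r,0}$, any $s+1$ vectors span. Therefore $h(N(A))=12s$ unless $A=A_0(a)$ for an address with $\phi(a)=1$. Likewise, $h(N(A'))=12s+6$ unless $A'=A_1(a')$ for an address with $\phi(a')=0$. Both exceptions cannot occur together, since $A_0(a)\subset A_1(a')$ implies $a=a'$.

*Keys.* Fix a link, and identify sets of elements with the spaces they span. Suppose we have linearly independent functionals $(f_\omega)_{\omega\in\Omega}$ on $\Sigma$ such that $f_\omega$ vanishes on $\Sigma_{S_n(\omega)}$. Then
$$f(v)=\sum_\omega f_\omega(v)\,\mathbf e_\omega$$
maps $\Sigma$ onto $Z$, and it maps $\Sigma_\ell$ into $Z_\ell$. Let $\kappa=\{v+f(v):v\in\Sigma\}$. This space has the dimension of $\Sigma$, and
$$\kappa\cap Z=0,\qquad\kappa+\Sigma=\Sigma\oplus Z,\qquad\Sigma_\ell\subseteq\kappa+Z_\ell.$$
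These relations give (1). It remains to find the functionals.

Consider a formula link. If $\omega$ satisfies a term $\tau$, let $f_\omega$ be coordinate $\omega$ of $G_\tau$. Otherwise $\omega$ is not consistent with $\phi$, so $t_r\ne\phi(a_r)$ for some $r$. In that case, let $f_\omega$ be a nonzero functional on summand $\omega$ of $X^{r,t_r}$ that vanishes on the exceptional hyperplane, extended by zero. By (2), $f_\omega$ vanishes where required. The functionals are independent because they are supported on different summands.

Consider an elimination link with indices $i$ and $b$. Let $\omega'$ be $\omega$ with bit $i$ set to $b$, and let $f_\omega$ be coordinate $\omega'$ of the register $Z^{i,\omega_i}$. This functional vanishes on the elements with subscript $(i,b)$, and on those with subscript $(l,\omega_l)$ for $l<i$. The map $\omega\mapsto(\omega_i,\omega')$ is injective, so the functionals are independent. ∎

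Propositions 8 and 9 prove Theorem 6.

## 4 Representing a covering system by a hypergraph

Fix an arbitrary covering system. We first represent it using sets with different upper bounds, which we call *capacities*. We then make all capacities equal.

### 4.1 A graph with capacities

Let $Q$ be the disjoint union of $J$ and $\mathcal E$. For $E\in\mathcal E$ put $N_E=E$, and extend the notation $N(R)$ to all $R\subseteq Q$. Let $P$ consist of $U$ and the following new vertices:

- a vertex $p_{ij}$ for each unordered pair of distinct $i,j\in J$, adjacent to $i$ and $j$;
- a vertex $p_*$, adjacent to every member of $\mathcal E$;
- a vertex $p_q$ for each $q\in Q$, adjacent to $q$.

In addition, make each $q\in Q$ adjacent to all of $N_q$, and make $P$ and $Q$ cliques. This defines a graph on $V=P\cup Q$. Since $U\in\mathcal E$, we have $\operatorname{nb}(Q)=P$.

Define
$$K_0=\rho s(s+1)+6s,\qquad\Lambda=K_0+\rho,$$
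$$\gamma_j=\rho(2s+2)+6\quad(j\in J),\qquad\gamma_E=c(E)+\Lambda\quad(E\in\mathcal E),$$
and let $w_0=1+\max_q\gamma_q$. We give the vertices outside $U$ the weights
$$w(q)=w_0,\qquad w(p_q)=w_0-\gamma_q,\qquad w(p_{ij})=2\rho,\qquad w(p_*)=K_0+\Lambda.$$
Vertices of $U$ have weight zero. Finally, put $K=w_0(|Q|+1)+K_0$.

Consider a prefix $R=R_i$ of an ordering, and let $a=|R\cap J|$ and $D=R\cap\mathcal E$. Its bag satisfies $B_i\cap U=N(R)$. The vertices $p_{ij}$ in the bag have total weight $\rho a(4s+3-a)$. Adding the other weights gives
$$w(B_i)=K-K_0+\beta(R),\tag{5}$$
where
$$\beta(R)=\psi(a)+\mathbf 1_{D\ne\emptyset}(K_0+\Lambda)-\sum_{E\in D}\big(c(E)+\Lambda\big),\qquad\psi(a)=\rho a(2s+1-a)-6a.$$
In particular,
$$\beta(R)=\begin{cases}K_0-c(E)&\text{if }R=\{E\},\\K_0-12s&\text{if }R\subseteq J,\ |R|=s,\\K_0-(12s+6)&\text{if }R\subseteq J,\ |R|=s+1.\end{cases}\tag{6}$$

We call $R$ *slack* if $\beta(R)+\rho\le K_0-1$. The bag of a slack prefix stays below level $K$ even if its part in $U$ has full rank.

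**Lemma 10.** *The set $R$ is slack in each of the following cases:*

1. *$|D|\ge2$;*
2. *$D=\emptyset$ and $a\notin\{s,s+1\}$;*
3. *$D\ne\emptyset$ and $a=2s+2$.*

*Proof.* We always have $\psi(a)\le\rho s(s+1)=K_0-6s$. In the first case, $\beta(R)\le\psi(a)+K_0-\Lambda=\psi(a)-\rho$. In the second, $a(2s+1-a)\le s(s+1)-2$, so $\beta(R)\le K_0-2\rho$. In the third, $\beta(R)\le K_0+\psi(2s+2)\le K_0-\rho(2s+2)$. ∎

Fix a *reference ordering* of $Q$ that starts with $U\in\mathcal E$, continues with the rest of $\mathcal E$, and ends with $J$. We assign capacities $c(e)$ to the following sets $e$:

- each $E\in\mathcal E$ has capacity $c(E)$, and $\emptyset$ has capacity $0$;
- each singleton $\{v\}$ with $v\notin U$ has capacity $w(v)$;
- for each bag $B_i$ of the reference ordering, $B_i\cap Q$ has capacity $w(B_i\cap Q)$, and $B_i\cap P$ has capacity $w(B_i\cap P)+\rho$.

Each of these sets lies in $P$ or in $Q$, and so is a clique. By (5), (6), and Lemma 10, **every bag of the reference ordering is a union of two sets whose capacities sum to at most $K$**.

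**Proposition 11.**

*(i) If $h_0$ is a solution, then $h(A)=h_0(A\cap U)+w(A)$ respects all capacities and covers every ordering at level $K$.*

*(ii) Let $(|V|+2)\varepsilon<1$. Suppose that a polymatroid $g$ on $V$ exceeds no capacity by more than $\varepsilon$ and covers every ordering at level $K-\varepsilon$. Then its restriction to $U$ is a $(|V|+1)\varepsilon$-solution.*

*Proof.* (i) The capacities hold by construction. Take an ordering, and let $a$ be the number of elements of $J$ that precede the first member $E$ of $\mathcal E$.

If $a\le s$, then $\psi(a)\ge0$. The prefix $R$ ending in $E$ satisfies
$$\beta(R)+h_0(N(R))\ge\psi(a)+K_0-c(E)+h_0(E)\ge K_0.$$
If $a\ge s+1$, then (S2) and (6) give the same lower bound for the prefix of size $s$ or for that of size $s+1$. In either case, (5) shows that the ordering is covered.

(ii) Put $\varepsilon'=(|V|+1)\varepsilon$. The singleton capacities give
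$$g(B_i)\le w(B_i)+|V|\varepsilon+g(N(R_i)).$$
By (5), every ordering therefore has a prefix $R$ with
$$\beta(R)+g(N(R))\ge K_0-\varepsilon'.\tag{7}$$
This prefix is not slack, since $g(U)\le\rho+\varepsilon$ and $\varepsilon+\varepsilon'<1$.

Given $E\in\mathcal E$, start an ordering with $E$, continue with the rest of $\mathcal E$, and end with $J$. By Lemma 10, all prefixes except $\{E\}$ are slack. Thus (6) and (7) give $g(E)\ge c(E)-\varepsilon'$. The capacity of $E$ gives the upper bound in (S1).

Given $A\subset A'$ as in (S2), order $J$ so that both are prefixes, and end with $\mathcal E$. All other prefixes are slack, so (6) and (7) give (S2). ∎

### 4.2 Unit capacities

Fix a rational $k>2$ and put $\sigma=(k-2)/2$. We will pad each set that has a capacity with new vertices, so that all edges receive the same bound. The new vertices also raise the level from $K$ to the required threshold.

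The *fractional cover number* $\operatorname{fc}(\mathcal W)$ of a hypergraph is the least total weight on its edges that gives each vertex weight at least one. By linear programming duality, it is also the largest total weight on its vertices that gives each edge weight at most one. Let $\mathcal W$ be a hypergraph on a new vertex set $W$ with
$$x=\operatorname{fc}(\mathcal W)=(3+\eta)/2,\qquad0\le\eta\le1.$$
Its role is to add a small surplus $\eta$, which will make an inequality strict.

Let $c_{\max}$ be the largest capacity. Choose the least integer $C$ such that $kC$ is an integer, $C\ge2c_{\max}+4$, and $\sigma C\ge K+3$. Put
$$M=kC-K-3\ge(2+\sigma)C,$$
and let $\Gamma$ be a set of $M$ new vertices, arranged cyclically. The hypergraph $H$ has vertex set $V\cup W\cup\Gamma$ and the following edges:

- $e\cup I$, for each set $e$ with a capacity and each cyclic interval $I\subseteq\Gamma$ of length $C-c(e)$;
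- $e\cup f\cup I$, for each such $e$, each edge $f$ of $\mathcal W$, and each cyclic interval of length $C-c(e)-2$;
- every pair of vertices, except the nonadjacent pairs of the graph on $V$.

All numbers used are polynomially bounded, so $H$ can be constructed in polynomial time. Its primal graph is the graph on $V$ with the vertices of $W\cup\Gamma$ made adjacent to all other vertices. Proposition 4 applies to the cliques $P\cup W\cup\Gamma$ and $Q$, and the bags of an ordering are now $B_i\cup W\cup\Gamma$.

**Proposition 12.**

*(i) If the covering system has a solution, then $\operatorname{subw}(H)\ge k+\eta/C$.*

*(ii) Put $\varepsilon=(1+2/\sigma)\eta$, and assume $(|V|+2)\varepsilon<1$. If $\bar h$ is edge-dominated and $\operatorname{width}_{\bar h}(H)\ge k$, then the restriction of $C\bar h(\cdot\mid\Gamma)$ to $U$ is a $(|V|+1)\varepsilon$-solution.*

*Proof.* (i) Extend the polymatroid of Proposition 11(i) by adding weights. Each vertex of $\Gamma$ has weight one. The weights on $W$ have total $2x$ and give each edge of $\mathcal W$ weight at most two.

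Every padded edge has value at most $C$. So does every pair, since each vertex has value at most $C/2$. Every ordering is covered at level $K+2x+M=kC+\eta$. Divide by $C$ and apply Proposition 4.

(ii) Put $h=C\bar h$, $g=h(\cdot\mid\Gamma)$, and $\theta=h(\Gamma)/M$. The $M$ intervals of length $\ell$ contain each vertex of $\Gamma$ exactly $\ell$ times. By Lemma 3, one of them has $h(I)\ge\ell\theta$. The intervals of length $C$ are edges, so $\theta\le1$.

Let $\delta=(1-\theta)C$. Choosing such an interval for each padded set, and using $g(A)\le h(A\cup I)-h(I)$, we obtain
$$g(e)\le c(e)+\delta,\qquad g(e\cup f)\le c(e)+2+\delta.\tag{8}$$

We next show that $\delta$ is small. Let $(y_f)$ be an optimal fractional cover of $\mathcal W$. Write a bag of the reference ordering as $e_1\cup e_2$, where $c(e_1)+c(e_2)\le K$. For $r=1,2$, give weight $y_f/2$ to each set $e_r\cup f$ and weight $1-x/2$ to $e_r$. These weights fractionally cover $e_1\cup e_2\cup W$. Lemma 3 and (8) yield
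$$g(e_1\cup e_2\cup W)\le K+2x+2\delta.$$
Moreover,
$$h(\Gamma)=M-\delta M/C\le M-(2+\sigma)\delta.$$
Thus $h$ is at most $kC+\eta-\sigma\delta$ on every bag of the reference ordering in $H$. That ordering is covered at level $kC$, so $\delta\le\eta/\sigma$.

Taking $e=\emptyset$ in (8) and applying Lemma 3 gives
$$g(W)\le x(2+\delta)\le3+\eta+2\delta.$$
Every ordering has a bag with $h(B_i\cup W\cup\Gamma)\ge kC$. For this bag,
$$g(B_i)\ge kC-M-g(W)\ge K-\eta-2\delta\ge K-\varepsilon.$$
By (8), $g$ exceeds no capacity by more than $\delta\le\varepsilon$. Proposition 11(ii) now applies. ∎

## 5 Deciding submodular width

### 5.1 An algorithm

The description of the width in [1] gives a nondeterministic algorithm.

**Proposition 13.** *Given $H$ and a rational $k$, deciding whether $\operatorname{subw}(H)>k$ is in NEXPTIME. The same holds for $\operatorname{subw}(H)\ge k$.*

*Proof.* Let $H$ have $v$ vertices. Guess a family $\mathcal B$ of vertex sets, and check that each tree decomposition with at most $v$ nodes has a bag in $\mathcal B$. There are $2^{O(v^2)}$ such decompositions. They suffice, because merging adjacent nested bags reduces any decomposition to one of them.

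Next, maximize $\zeta$ over edge-dominated polymatroids $h$ with $h(B)\ge\zeta$ for all $B\in\mathcal B$. This is a linear program of size $2^{O(v)}$. Its value is at most $\operatorname{subw}(H)$. Equality holds if $\mathcal B$ consists of the sets on which an optimal polymatroid is at least $\operatorname{subw}(H)$. Finally, compare the value with $k$. ∎

### 5.2 Complexity of deciding submodular width

**Theorem 14.** *For every fixed rational $k>2$, deciding whether $\operatorname{subw}(H)\le k$ is coNEXPTIME-complete. The same holds for deciding whether $\operatorname{subw}(H)<k$.*

By the nondeterministic time hierarchy theorem, these problems are in neither NP nor coNP, and hence not in P. This conclusion needs no complexity assumption. The theorem also shows that the width cannot be computed in time $2^{\operatorname{poly}(|H|)}$ unless EXPTIME = NEXPTIME.

*Proof.* Membership follows from Proposition 13. For hardness, take a formula $F$, the covering system of Theorem 6, and the set $V$ of Section 4.1. Choose $m=O(n+\log|V|)$ such that
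$$(|V|+2)(1+2/\sigma)\,9^{-m}<\frac1{6n2^n}.$$
Lemma 16 in Appendix A provides a hypergraph $\mathcal W$ of size polynomial in $m$ with $0<\eta\le9^{-m}$. Construct $H$ as in Section 4.2.

If $F$ is oracle satisfiable, then Theorem 6 and Proposition 12(i) give $\operatorname{subw}(H)>k$. If it is not, then $\operatorname{subw}(H)<k$, since otherwise Proposition 12(ii) would give an approximate solution that Theorem 6 excludes. The construction is a polynomial-time many-one reduction. ∎

### 5.3 Entropic width

A set function is *almost entropic* if it is a limit of joint entropy functions of finitely valued random variables. These functions are polymatroids, and they form a closed convex cone containing all nonnegative weight functions [20]. The *entropic width* is obtained by restricting Definition 2 to this cone; see [1, 14]. Yashfe [19] proves that no algorithm decides whether a given nonnegative integer-valued set function is almost entropic.

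**Theorem 15.** *For every fixed rational $k>2$, it is undecidable whether a hypergraph has entropic width at least $k$.*

*Proof.* Let $v$ be a nonnegative integer-valued function on the subsets of a finite set $U_0$, with $v(\emptyset)=0$. Put $U=U_0\cup\{u\}$ for a new element $u$. Prescribe the values of $v$ on all subsets of $U_0$, the value $30$ on $\{u\}$, and the value $v(U_0)+30$ on $U$. Let $s=2$ and $N_j=\{u\}$ for every $j$, so that (S2) follows from (S1). This covering system has an almost entropic solution if and only if $v$ is almost entropic.

Construct $H$ with $\mathcal W$ a triangle, so that $\eta=0$. The proof of Proposition 12(i) only adds weights and rescales, and these operations preserve the cone. An almost entropic solution therefore gives entropic width at least $k$.

Conversely, suppose the entropic width is at least $k$. By compactness, it is attained by some $\bar h$. Proposition 12(ii), with $\varepsilon=0$, shows that $C\bar h(\cdot\mid\Gamma)$ restricts to a solution. A conditional entropy function is a convex combination of entropy functions. Taking limits, we see that this solution is almost entropic. ∎

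## 6 Conclusion

We have shown that recognizing submodular width at most $k$ is coNEXPTIME-complete for every fixed rational $k>2$, and that recognizing entropic width at least $k$ is undecidable. Both results come from expressing a system of rank conditions as the requirement that every ordering of a clique be covered.

The padding argument needs $k>2$, and we have not determined the complexity for $1<k\le2$. Our hypergraphs have large edges, and the gap in our reduction is exponentially small. The complexity for edges of bounded size with $k$ part of the input, and the complexity of approximating the width, are therefore not settled here.

## Appendix A: Fractional cover numbers close to 3/2

**Lemma 16.** *For each $m\ge0$, one can construct, in time polynomial in $m$, a hypergraph $\mathcal W$ with*
$$\tfrac32<\operatorname{fc}(\mathcal W)\le\tfrac12\,(3+9^{-m}).$$

*Proof.* By duality, for any hypergraph $\mathcal A$,
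$$\frac1{\operatorname{fc}(\mathcal A)}=\max_y\min_v\sum_{f\ni v}y_f=\min_p\max_f\sum_{v\in f}p_v,$$
where $y$ and $p$ range over probability vectors on the edges and the vertices, respectively.

Suppose $\operatorname{fc}(\mathcal A)>1$. Let $\mathcal A^\dagger$ have the edges of $\mathcal A$ as vertices, and an edge $\{f:v\notin f\}$ for each vertex $v$ of $\mathcal A$. Applying the second formula to $\mathcal A^\dagger$ and the first to $\mathcal A$ gives
$$\frac1{\operatorname{fc}(\mathcal A^\dagger)}=1-\frac1{\operatorname{fc}(\mathcal A)}.$$

Start with two disjoint singleton edges, which have cover number $2$. In each step, add a disjoint triangle and then apply $\dagger$. A triangle has cover number $3/2$, so a step changes the cover number from $x\ge1$ to
$$x'=\frac{x+3/2}{x+1/2},\qquad\text{and}\qquad x'-\frac32=-\frac{x-3/2}{2x+1}.$$
The difference from $3/2$ changes sign and shrinks by a factor of at least three. After $2m$ steps it is positive and at most $9^{-m}/2$. The resulting hypergraph has $6m+2$ vertices and as many edges. ∎
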